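# Out(Fₙ) has no proper isometric action on an Lᵖ-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge 200$ and $1<p<\infty$. We show that every quasi-cocycle of $\mathrm{Aut}(F_n)$ or $\mathrm{Out}(F_n)$ with values in an $L^p$-space is bounded on the powers of a Nielsen transvection. Hence these groups do not act properly by affine isometries on any $L^p$-space.

The main step is property (T) for certain groups of automorphisms of a free product $A*F_k$ which fix $A$. Once $k$ exceeds an absolute constant, this holds for every finitely generated group $A$.

**Résumé.** Soient $n\ge 200$ et $1<p<\infty$. Nous montrons que tout quasi-cocycle de $\mathrm{Aut}(F_n)$ ou de $\mathrm{Out}(F_n)$ à valeurs dans un espace $L^p$ est borné sur les puissances d'une transvection de Nielsen. Ces groupes n'agissent donc proprement par isométries affines sur aucun espace $L^p$.

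L'étape principale est la propriété (T) pour certains groupes d'automorphismes d'un produit libre $A*F_k$ qui fixent $A$. Dès que $k$ dépasse une constante absolue, elle vaut pour tout groupe $A$ de type fini.

## 1 Introduction

Let $G$ be a countable group acting by linear isometries on a Banach space $X$. A map $b:G\to X$ is a *quasi-cocycle* if its defect
$$\sup_{g,h\in G}\|b(gh)-b(g)-g\,b(h)\|$$
is finite, and a *cocycle* if the defect is zero. It is *proper* if $\|b(g)\|\to\infty$ as $g$ leaves the finite subsets of $G$. Cocycles correspond to affine isometric actions $u\mapsto gu+b(g)$, and such an action is called proper when its cocycle is.

By an $L^p$-space we mean a real or complex space $L^p(\mu)$, or the noncommutative $L^p$-space of a von Neumann algebra.

A group with a proper action on a Hilbert space has the Haagerup property. At the other extreme, a group with Kazhdan's property (T) has a fixed point in every isometric action on a Hilbert space. This remains true on $L^p(\mu)$ for $1<p\le 2$ and for $p$ slightly larger than $2$, see [1].

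For large $p$ the picture is different. Yu [19] proved that every hyperbolic group, Kazhdan or not, acts properly on some $\ell^p$-space. Nica [14] obtained such actions from the boundary, and Chatterji and Dahmani [7] treated relatively hyperbolic groups. Hyperbolic groups also have proper quasi-cocycles with values in a Hilbert space [13].

It is natural to ask whether Yu's theorem extends to $\mathrm{Aut}(F_n)$ and $\mathrm{Out}(F_n)$. As far as we know this has remained open. These groups have property (T) for $n\ge4$, by work of Kaluba, Nowak and Ozawa [11], Kaluba, Kielak and Nowak [10], and Nitsche [15]. But that excludes only a bounded range of exponents.

The familiar ways to exclude all exponents at once are to find a higher rank lattice, a copy of $\mathbb Z^2\rtimes \mathrm{SL}_2(\mathbb Z)$, or expanders in the Cayley graph. None of these is available in $\mathrm{Out}(F_n)$: it contains no higher rank lattice [6], its solvable subgroups are virtually abelian [3], and it is exact [4]. Acylindrical hyperbolicity does not decide the question either, since Minasyan and Osin [12] constructed acylindrically hyperbolic groups with the fixed point property on all $L^p(\mu)$.

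We answer the question in the negative for every $n\ge200$, a bound which does not depend on $p$. More precisely, every quasi-cocycle with values in an $L^p$-space, $1<p<\infty$, is bounded on the cyclic group generated by a Nielsen transvection. For quasi-cocycles this is new even when $p=2$. The same conclusion holds on the group of all transvections $x\mapsto xa$, where $a$ runs through a free factor of large corank.

The argument needs a Kazhdan group which commutes with one transvection and contains other transvections with the same multiplier. We prove property (T) for such groups, starting from the Kazhdan constants found in [10].

The algebraic input is that a product of two transvections with the same multiplier is conjugate to a single one. Relations of this kind were used by Gersten [9] and Bridson [5] to restrict actions on CAT(0) spaces. Sauer and Schesler [17] call this the absorption property. Extending a limiting argument of Nitsche, they combine it with averaging over many letters to prove property (T) in large rank. Our section 4 is a quantitative and relative variant of their idea. The use of a commuting subgroup in Lemma 2(ii) is standard, compare [18] and [1].

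Section 2 collects the facts on Hilbert spaces and $L^p$-spaces that we need. In section 3 we introduce the groups of automorphisms and record their relations. Property (T) is proved in section 4, and the theorem on quasi-cocycles in section 5.

## 2 Some Banach space tools

We write $X^\Lambda$ for the space of vectors fixed by a group $\Lambda$. For $1<p<\infty$ every $L^p$-space is uniformly convex and smooth. Smoothness means that for each $u\neq0$ there is exactly one real linear functional $\xi$ with $\|\xi\|=1$ and $\xi(u)=\|u\|$.

Although property (T) does not give fixed points on all $L^p$-spaces, it does give a spectral gap on all of them.

**Theorem 1** (Bader, Furman, Gelander, Monod [1, Theorem A]; Olivier [16]). *Let $\Lambda$ be a Kazhdan group with a finite generating set $\Sigma$. Suppose that $\Lambda$ acts by linear isometries on an $L^p$-space $X$, where $1<p<\infty$. Then there is a constant $K$ such that*
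$$\operatorname{dist}(u,X^\Lambda)\le K\max_{s\in\Sigma}\|su-u\|\qquad u\in X.$$

The paper [16] covers arbitrary von Neumann algebras, and the real case follows from the complex one by complexification.

Now let $\Gamma$ be a group with a finite generating set $S$ and Kazhdan constant $\kappa>0$. For a unitary representation of $\Gamma$ on $H$, let $P$ be the orthogonal projection onto $H^\Gamma$. By the definition of $\kappa$,
$$\|y-Py\|\le\kappa^{-1}\max_{s\in S}\|sy-y\|\qquad y\in H.\tag{1}$$

**Lemma 1.** *Let $y_1,\dots,y_k\in H$ have norm at most $\delta$. Assume that each $s\in S$ fixes $y_i$ for all but at most two indices $i$. Then the mean $\bar y=\frac1k\sum_i y_i$ satisfies*
$$\|\bar y-P\bar y\|\le \frac{4\delta}{k\kappa}.$$

*Proof:* For $s\in S$, at most two of the vectors $sy_i-y_i$ are non-zero, and each has norm at most $2\delta$. So $\|s\bar y-\bar y\|\le4\delta/k$, and (1) applies. ∎

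We end this section with two properties of quasi-cocycles.

**Lemma 2.** *Let $b:G\to X$ be a quasi-cocycle of defect $\Delta$.*

*(i) For all $g,h,x\in G$,*
$$\|b(gxh)-g\,b(x)\|\le\|b(g)\|+\|b(h)\|+2\Delta .$$

*(ii) Let $X$ be an $L^p$-space with $1<p<\infty$, and let $\Lambda\le G$ be a Kazhdan group. Then $b$ maps the centraliser of $\Lambda$ into a bounded neighbourhood of $X^\Lambda$.*

*Proof:* Up to an error of norm at most $2\Delta$, the vector $b(gxh)$ equals $b(g)+g\,b(x)+gx\,b(h)$. This gives (i).

For (ii), let $x$ commute with $\Lambda$ and let $s$ belong to a fixed finite generating set of $\Lambda$. The vector $b(sx)=b(xs)$ is within $\|b(s)\|+\Delta$ of both $s\,b(x)$ and $b(x)$. Hence
$$\|s\,b(x)-b(x)\|\le 2\|b(s)\|+2\Delta .$$
The right hand side does not depend on $x$, so Theorem 1 gives the claim. ∎

## 3 Free products, their transvections and the relations between them

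Let $A$ be a group and let $F_k$ be free on $x_1,\dots,x_k$, with $k\ge4$. We compose automorphisms as functions. When we describe an automorphism of $A*F_k$, it fixes $A$ pointwise and fixes every letter that is not mentioned, unless we say otherwise.

The Nielsen transvections are
$$\rho_{ij}:x_i\mapsto x_ix_j,\qquad \lambda_{ij}:x_i\mapsto x_jx_i\qquad i\ne j .$$
Let $S$ consist of these automorphisms and their inverses. It generates the subgroup $\Gamma=\mathrm{SAut}(F_k)$ of index two in $\mathrm{Aut}(F_k)$, which contains the even permutations of the letters.

For $a\in A$ put
$$t_i(a):x_i\mapsto x_ia .$$
Each $t_i$ is a homomorphism from $A$ to $\mathrm{Aut}(A*F_k)$. For a subgroup $B\le A$ we define
$$\Lambda_k(B)=\langle\,\Gamma,\ t_1(B)\,\rangle\le\mathrm{Aut}(A*F_k).$$

**Lemma 3.** *Let $a,a'\in A$ and $i\ne j$.*

*(i) $\sigma t_i(a)\sigma^{-1}=t_{\sigma(i)}(a)$ for every permutation $\sigma$ of the letters. In particular $\Lambda_k(B)$ contains all the groups $t_i(B)$.*

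*(ii) $t_i(a)$ commutes with $t_j(a')$. It also commutes with $\rho_{lm}$ and $\lambda_{lm}$ whenever $i\notin\{l,m\}$.*

*(iii) $\rho_{ji}^{-1}\,t_i(a)\,\rho_{ji}=t_i(a)\,t_j(a)$.*

*Proof:* Parts (i) and (ii) follow by evaluating on the letters. In (iii) the left hand side sends $x_i$ to $x_ia$ and fixes every letter other than $x_i$ and $x_j$. On $x_j$ it acts by
$$x_j\mapsto x_jx_i\mapsto x_jx_ia\mapsto x_jx_i^{-1}x_ia=x_ja .\qquad∎$$

We need the following estimate for $\Gamma$.

**Theorem 2** (Kaluba, Kielak, Nowak [10]). *For $k\ge9$ the Kazhdan constant of $\mathrm{SAut}(F_k)$ with respect to $S$ satisfies*
$$\kappa^2\ \ge\ \frac{1.316\,(k-2)}{6\,(k^2-k)} .$$

For $k\ge13$ this gives $\kappa^2\ge1/(5k)$. From now on we assume $k\ge 13$ and put
$$\varepsilon=\sqrt{80/k},\qquad\text{so that}\qquad \frac4{k\kappa}\le\varepsilon .$$

**Remark 1.** The numerical value in Theorem 2 affects only our bounds on the rank. Any estimate with $k\kappa\to\infty$ would give the same results for all sufficiently large $k$.

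Fix a unitary representation of $\Lambda_k(A)$ on $H$, and let $P$ be the projection onto $H^\Gamma$. For $v\in H^\Gamma$, parts (i) and (iii) of Lemma 3 give
$$\|t_i(a)t_j(a)v-v\|=\|t_i(a)v-v\|=\|t_1(a)v-v\|\qquad i\ne j.\tag{2}$$

For a subgroup $B\le A$, let $E_i^B$ be the orthogonal projection onto the vectors fixed by $t_i(B)$.

**Lemma 4.** *Let $v\in H^\Gamma$. Define $y_1,\dots,y_k$ either by $y_i=t_i(a)v-v$ for a fixed $a\in A$, or by $y_i=E_i^Bv-v$ for a fixed $B\le A$. Then*
$$P\bar y=Py_1\qquad\text{and}\qquad\|\bar y-P\bar y\|\le\varepsilon\|y_1\| .$$

*Proof:* If $\sigma$ is an even permutation with $\sigma(1)=i$, then $y_i=\sigma y_1$ by Lemma 3(i). Hence $\|y_i\|=\|y_1\|$ and $Py_i=Py_1$.

A transvection with indices $l,m$ fixes $v$. For $i\notin\{l,m\}$ it commutes with $t_i(A)$, and therefore also with $E_i^B$, so it fixes $y_i$. Now Lemma 1 applies. ∎

## 4 Construction of a family of Kazhdan groups

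We keep the representation fixed and write $\mathrm{Fix}(B)$ for the space of vectors fixed by $\Lambda_k(B)$. The first case is that of a cyclic group $B$.

**Proposition 1.** *Let $k\ge198$, $a\in A$ and $v\in H^\Gamma$. Then*
$$\operatorname{dist}\big(v,\mathrm{Fix}(\langle a\rangle)\big)\le2\,\|t_1(a)v-v\| .$$

*Proof:* Write $t_i=t_i(a)$. Let $D$ be the restriction of $P(2-t_1-t_1^{-1})$ to $H^\Gamma$. This operator is self-adjoint, and
$$\langle Dv,v\rangle=\|t_1v-v\|^2\qquad v\in H^\Gamma .$$
So $D\ge0$ and $\ker D=\mathrm{Fix}(\langle a\rangle)$.

Given $v\in H^\Gamma$, put
$$\delta=\|t_1v-v\|,\qquad y_i=t_iv-v,\qquad z_i=t_i^{-1}v-v .$$
All the vectors $y_i$ and $z_i$ have norm $\delta$. For $i\ne j$, equation (2) shows that
$$\|y_j-z_i\|=\|t_it_jv-v\|=\delta,$$
and so $\operatorname{Re}\langle y_j,z_i\rangle=\delta^2/2$. For $i=j$ we use the trivial bound $\operatorname{Re}\langle y_i,z_i\rangle\ge-\delta^2$. Averaging over all pairs, we get
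$$\operatorname{Re}\langle\bar y,\bar z\rangle\ \ge\ \Big(\frac12-\frac3{2k}\Big)\delta^2 .\tag{3}$$

For an upper bound we apply Lemma 4 to $a$ and to $a^{-1}$. It gives $P\bar y+P\bar z=-Dv$, and it bounds the components of $\bar y$ and $\bar z$ orthogonal to $H^\Gamma$ by $\varepsilon\delta$. Since $\operatorname{Re}\langle u,u'\rangle\le\frac14\|u+u'\|^2$ for any two vectors,
$$\operatorname{Re}\langle\bar y,\bar z\rangle\ \le\ \operatorname{Re}\langle P\bar y,P\bar z\rangle+\varepsilon^2\delta^2\ \le\ \frac14\|Dv\|^2+\frac{80}k\,\delta^2 .\tag{4}$$

Comparing (3) and (4), we find
$$\|Dv\|^2\ \ge\ \Big(2-\frac{326}k\Big)\delta^2\ \ge\ \frac14\langle Dv,v\rangle .$$
This holds for all $v\in H^\Gamma$, so $D^2\ge\frac14D$. The spectrum of $D$ therefore lies in $\{0\}\cup[\frac14,\infty)$. It follows that $\operatorname{dist}(v,\ker D)^2\le4\langle Dv,v\rangle=4\delta^2$. ∎

For a general group $A$ we want the bound on $k$ to be independent of the number of generators. To achieve this we join two subgroups at a time. For $B\le A$ define a seminorm on $H^\Gamma$ by
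$$d_B(v)=\sup_{a\in B}\|t_1(a)v-v\| .$$
Clearly
$$d_B(v)\le2\operatorname{dist}(v,\mathrm{Fix}(B))\le 2\|v\|.\tag{5}$$

**Lemma 5.** *Let $B,B'\le A$ and $v\in H^\Gamma$, and put $v'=PE_1^Bv$. Then*

*(i) $\|v'-v\|\le d_B(v)$,*

*(ii) $d_{B'}(v')\le d_{B'}(v)+(2\varepsilon+2/k)\,d_B(v)$,*

*(iii) $d_B(v')\le(\sqrt3/2+2\varepsilon)\,d_B(v)$.*

*Proof:* Write $E_i=E_i^B$ and $d=d_B(v)$. The vector $E_1v$ lies in the closed convex hull of $t_1(B)v$. Hence $\|E_1v-v\|\le d$, which gives (i). By Lemma 4,
$$v'=\frac1k\sum_{i=1}^kE_iv+e\qquad\text{with }\|e\|\le\varepsilon d .$$

Let $a\in A$, and put $T=t_1(a)$ and $y=Tv-v$. Since $T$ commutes with $E_i$ for $i\ge2$,
$$Tv'-v'=\frac1k\sum_{i=2}^kE_iy+\frac1k(T-1)E_1v+(T-1)e .\tag{6}$$
Here $\|E_iy\|\le\|y\|$ and $\|(T-1)E_1v\|\le\|y\|+2d$. So the norm of (6) is at most $\|y\|+(2/k+2\varepsilon)d$. Taking the supremum over $a\in B'$ proves (ii).

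Now suppose that $a\in B$. Then $(T-1)E_1v=0$. Fix $i\ge2$ and put $y'=t_i(a)Tv-v$. We have
$$y'-y=(t_i(a)-1)Tv=T(t_i(a)-1)v .$$
The first expression shows that $E_iy'=E_iy$. The second, together with (2), shows that $\|y'-y\|=\|y'\|=\|y\|$. By the parallelogram law,
$$\|E_iy\|=\Big\|E_i\,\frac{y+y'}2\Big\|\le\Big\|\frac{y+y'}2\Big\|=\frac{\sqrt3}2\|y\| .$$
Inserting this in (6) proves (iii). ∎

Put $k_0=2\cdot10^6$. We have made no attempt to optimise this constant.

**Proposition 2.** *Let $k\ge k_0$, $B,B'\le A$ and $v\in H^\Gamma$. Then*
$$\operatorname{dist}\big(v,\mathrm{Fix}(\langle B,B'\rangle)\big)\le20\,\big(d_B(v)+d_{B'}(v)\big).$$

*Proof:* Let $N=d_B+d_{B'}$. Interchanging $B$ and $B'$ if necessary, assume that $d_B(v)\ge N(v)/2$. Take $v'$ as in Lemma 5. Since $\varepsilon<0.0064$,
$$N(v')\le N(v)-\Big(1-\frac{\sqrt3}2-4\varepsilon-\frac2k\Big)d_B(v)\le N(v)-\frac1{10}d_B(v)\le\frac{19}{20}N(v).$$
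Moreover $\|v'-v\|\le N(v)$.

Repeating this step gives a Cauchy sequence in $H^\Gamma$. Its limit $v_\infty$ satisfies $\|v_\infty-v\|\le20N(v)$. By (5) the seminorm $N$ is continuous, so $N(v_\infty)=0$. Thus $v_\infty$ is fixed by $\Gamma$, $t_1(B)$ and $t_1(B')$. ∎

**Theorem 3.** *The group $\Lambda_k(A)$ has property (T) in each of the following cases:*

*(i) $A$ is cyclic and $k\ge198$;*

*(ii) $A$ is finitely generated and $k\ge k_0$.*

*Proof:* Let $a_1,\dots,a_m$ generate $A$, with $m=1$ in case (i). We claim that there is a constant $C_m$, depending only on $m$, such that
$$\operatorname{dist}(v,\mathrm{Fix}(A))\le C_m\max_j\|t_1(a_j)v-v\|\qquad v\in H^\Gamma .\tag{7}$$
For $m=1$ this is Proposition 1. For the induction step, apply Proposition 2 to $B=\langle a_1,\dots,a_{m-1}\rangle$ and $B'=\langle a_m\rangle$. By (5) we may take $C_m=40(C_{m-1}+2)$.

Now let $u$ be a unit vector which is moved by at most $\eta$ by each element of $S\cup\{t_1(a_1),\dots,t_1(a_m)\}$. By (1), the vector $v=Pu$ is within $\eta/\kappa$ of $u$. So each $t_1(a_j)$ moves $v$ by at most $\eta+2\eta/\kappa$. If $\eta$ is small enough in terms of $m$ and $\kappa$, then (7) gives $\operatorname{dist}(u,\mathrm{Fix}(A))<1$. Hence $\mathrm{Fix}(A)\neq\{0\}$. ∎

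The following consequence is not needed later.

**Corollary 1.** *Let $A$ be finitely generated, freely indecomposable and not infinite cyclic, and let $k\ge k_0$. Then $\mathrm{Out}(A*F_k)$ has property (T) if and only if $\mathrm{Out}(A)$ has it.*

*Proof:* We may assume that $A$ is non-trivial. Every automorphism of $A*F_k$ maps $A$ to a conjugate, and $A$ is its own normaliser. So restriction defines a surjection $\mathrm{Out}(A*F_k)\to\mathrm{Out}(A)$, which gives one implication.

By Fouxe-Rabinovitch [8], $\mathrm{Aut}(A*F_k)$ is generated by $\mathrm{Aut}(A)\times\mathrm{Aut}(F_k)$, by the maps $x_i\mapsto x_ia$ and $x_i\mapsto ax_i$, and by the maps which conjugate $A$ by a letter and fix $F_k$. The group $\mathrm{Aut}(A)\times\mathrm{Aut}(F_k)$ normalises $\Lambda_k(A)$, so $\Lambda_k(A)$ contains the maps $x_i\mapsto ax_i$.

Up to an inner automorphism, a map which conjugates $A$ by a letter, or by an element of $A$, and fixes $F_k$ also lies in $\Lambda_k(A)$. Hence the image of $\Lambda_k(A)$ in $\mathrm{Out}(A*F_k)$ is normal, and the quotient by it is a quotient of $\mathrm{Out}(A)\times\mathbb Z/2$. Since property (T) passes to quotients and extensions, Theorem 3 gives the other implication. ∎

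## 5 Actions on Lᵖ-spaces

We now adjoin one more letter $x_0$, so that $F_{k+1}=\langle x_0\rangle*F_k$. The group $\Lambda_k(A)$ acts on $A*F_{k+1}$ by fixing $x_0$, and $t_0(a)$ is the automorphism $x_0\mapsto x_0a$. Our main result is the following.

**Theorem 4.** *Let $1<p<\infty$ and let $X$ be an $L^p$-space.*

*(i) Let $n\ge200$, and let $\mathrm{Aut}(F_n)$ or $\mathrm{Out}(F_n)$ act on $X$ by linear isometries. Then every quasi-cocycle with values in $X$ is bounded on the powers of each Nielsen transvection. In particular it is not proper.*

*(ii) Let $A$ be finitely generated and $k\ge k_0$, and let $\mathrm{Aut}(A*F_{k+1})$ or $\mathrm{Out}(A*F_{k+1})$ act on $X$ by linear isometries. Then every quasi-cocycle with values in $X$ is bounded on $t_0(A)$.*

Before the proof we draw two consequences.

**Corollary 2.** *For $n\ge200$, no finite index subgroup of $\mathrm{Aut}(F_n)$ or $\mathrm{Out}(F_n)$ acts properly by affine isometries on an $L^p$-space, for any $1<p<\infty$.*

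*Proof:* A proper action on $X$ of a subgroup of index $d$ induces a proper action of the whole group on the $\ell^p$-sum of $d$ copies of $X$. This sum is again an $L^p$-space, which contradicts Theorem 4(i). ∎

**Corollary 3.** *Let $e_1,\dots,e_n$ be a basis of $F_n$, and let $n\ge m+k_0$. Let $U_m$ be the group of automorphisms which fix $e_i$ for $i>m$ and satisfy*
$$e_i\mapsto u_ie_iv_i,\qquad u_i,v_i\in\langle e_1,\dots,e_{i-1}\rangle,\qquad i\le m .$$
*Then every quasi-cocycle of $\mathrm{Aut}(F_n)$ with values in an $L^p$-space, $1<p<\infty$, is bounded on $U_m$.*

*Proof:* Every element of $U_m$ is a product $\theta_m\cdots\theta_2$, where $\theta_i$ sends $e_i$ to $u_ie_iv_i$ and fixes the other letters. Apply Theorem 4(ii) with $A=\langle e_1,\dots,e_{i-1}\rangle$ and $x_0=e_i$. It shows that the quasi-cocycle is bounded on the maps $e_i\mapsto e_iv_i$. Conjugation by the inversion of $e_i$ and Lemma 2(i) give the same for the maps $e_i\mapsto u_ie_i$. It is therefore bounded on the product of these finitely many subgroups. ∎

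**Remark 2.**

(i) The subgroups in Theorem 4 cannot be replaced by the whole group. Indeed, $\mathrm{Out}(F_n)$ has unbounded quasi-cocycles with values in $L^p$-spaces, by Bestvina, Bromberg and Fujiwara [2].

(ii) We do not decide whether $\mathrm{Out}(F_n)$ has a fixed point in every isometric action on every $L^p$-space. The ranks below $200$ also remain open.

(iii) The proof uses only that $X$ is uniformly convex and smooth and that it satisfies the conclusion of Theorem 1. It does not cover arbitrary uniformly convex spaces.

*Proof of Theorem 4:* A quasi-cocycle of the outer automorphism group pulls back to the automorphism group, so it is enough to treat the latter.

For (i), write $F_n=A*F_{k+1}$ with $A$ infinite cyclic and $k=n-2\ge198$. Then $t_0(A)$ is generated by a Nielsen transvection. All Nielsen transvections are conjugate in $\mathrm{Aut}(F_n)$, and they have infinite order in $\mathrm{Out}(F_n)$, as their action on homology shows. By Lemma 2(i), it therefore suffices in both parts to prove boundedness on $t_0(A)$.

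In both parts $\Lambda=\Lambda_k(A)$ is a Kazhdan group, by Theorem 3. It fixes $A$ and $x_0$ and preserves $A*F_k$, so it commutes with $t_0(A)$. Lemma 3, applied to the letters $x_0,\dots,x_k$ and to the letters $x_1,\dots,x_k$, supplies the remaining hypotheses of the next lemma. That lemma completes the proof. ∎

**Lemma 6.** *Let $\Lambda$ be a Kazhdan subgroup of a group $G$. Let $t_0(a),t_1(a),t_2(a)\in G$ be given for each $a$ in a set $A$, and assume:*

*(i) $t_0(a)$ commutes with $\Lambda$, while $t_1(a)$ and $t_2(a)$ belong to $\Lambda$;*

*(ii) $t_0(a)$ and $t_1(a)t_0(a)$ are conjugate to $t_1(a)$ by elements of $G$ which do not depend on $a$;*

*(iii) $t_2(a)$ and $t_1(a)t_2(a)$ are conjugate to $t_1(a)$ by elements of $\Lambda$ which do not depend on $a$.*

*Then every quasi-cocycle $b$ of $G$ with values in an $L^p$-space $X$, $1<p<\infty$, is bounded on $\{t_0(a):a\in A\}$.*

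*Proof:* Below, $O(1)$ stands for a number or a vector whose size is bounded independently of $a$.

By (i) and Lemma 2(ii), there are vectors $u_a\in X^\Lambda$ with $b(t_0(a))=u_a+O(1)$. Put
$$r_a=\|u_a\|,\qquad w_a=b(t_1(a)),\qquad z_a=b(t_1(a)t_0(a)).$$
We must show that $r_a$ is bounded. By (ii) and Lemma 2(i),
$$\|w_a\|=r_a+O(1),\qquad\|z_a\|=r_a+O(1).\tag{8}$$
Since $t_1(a)$ lies in $\Lambda$, it fixes $u_a$. Hence
$$z_a=w_a+t_1(a)\,b(t_0(a))+O(1)=w_a+u_a+O(1).\tag{9}$$

Suppose that $r_a\ne0$, and let $\xi_a$ be the real linear functional of norm one with $\xi_a(u_a)=r_a$. It is unique and $u_a$ is fixed by $\Lambda$, so $\xi_a$ is $\Lambda$-invariant. By (iii) and Lemma 2(i),
$$\xi_a\big(b(t_2(a))\big)=\xi_a(w_a)+O(1),\qquad \xi_a\big(b(t_1(a)t_2(a))\big)=\xi_a(w_a)+O(1).$$
On the other hand, the quasi-cocycle inequality and the invariance of $\xi_a$ give
$$\xi_a\big(b(t_1(a)t_2(a))\big)=\xi_a(w_a)+\xi_a\big(b(t_2(a))\big)+O(1).$$
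These three equations imply $\xi_a(w_a)=O(1)$. With (9) we obtain
$$\|u_a+z_a\|\ \ge\ \xi_a(u_a+z_a)=2r_a+O(1).\tag{10}$$

Assume now that $r_a\to\infty$ along a sequence. The vectors $u_a/r_a$ have norm one. By (8) and (10),
$$\|z_a/r_a\|\to1\qquad\text{and}\qquad\|u_a/r_a+z_a/r_a\|\to2 .$$
Uniform convexity then forces $\|z_a-u_a\|/r_a\to0$. But (8) and (9) show that this quotient tends to $1$. This contradiction proves the lemma. ∎
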